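\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.8cm,vmargin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\An}{\mathbb A}
\newcommand{\cw}{\mathbf c}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Osc}{Osc}

\begin{document}
\title[FK interfaces on a torus]{Configurations of FK interfaces on a torus\\ and the compactified free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of the partition function of the critical FK model on a square lattice torus, and of the probabilities of all topological configurations of its interfaces, for every $1\le q<4$. The limits are those predicted by Di Francesco, Saleur and Zuber, by Pinson and by Arguin. They follow from a theorem on the six-vertex model with $\sqrt3\le\cw<2$: on the torus, its height function and its partition function converge to those of the compactified free field. In particular, the low-lying spectrum of the transfer matrix converges to the conformal spectrum, with all multiplicities.
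\end{abstract}
\maketitle

\section{Introduction}

In 1986, Cardy \cite{Car} pointed out that the partition function of a critical lattice model on a large torus should encode the central charge and all scaling dimensions of its conformal field theory, with their multiplicities. A year later, Di Francesco, Saleur and Zuber \cite{DSZ} predicted this partition function for the six-vertex and FK models by Coulomb gas arguments. Pinson \cite{Pin}, prompted by the study \cite{LPS} of percolation, and then Arguin \cite{Arg} derived from the same picture the probabilities with which clusters wind around the torus. As far as we know, formulas of this kind have been proved only for free fermion models, see \cite{BdT,DG,FF}. In the interacting case, the Bethe ansatz gives rigorous information on particular eigenvalues of the transfer matrix \cite{DKKMT,Koz}, but it has not given a complete list of the low-lying ones.

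In a simply connected domain, the topology of the FK interfaces is described by their arc configuration. Kemppainen and Smirnov \cite{KS} found the scaling limit of the FK Ising interfaces given this configuration. The planar theory has since gone well beyond the Ising model. The six-vertex height function converges to the Gaussian free field in the plane \cite{DKLM} and in simply connected domains \cite{ADHLM}, and the preprint \cite{OAI} gives the convergence of FK interfaces to SLE for $1\le q<4$. On a torus, homology classes take the place of arc configurations. The planar theorems do not give the weights of these classes. Nor do they exclude degrees of freedom which appear in the spectrum but which the height function does not see. We settle both questions here. Of the three recent works, we use only \cite{DKLM}.

\subsection{FK model on a torus}

Throughout the paper,
\[
 1\le q<4,\qquad \sqrt q=2\cos\gamma,\qquad \cw=2\cos\frac\gamma2,\qquad g=1-\frac\gamma\pi,
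\]
where $0<\gamma\le\pi/3$. For even integers $L,M>0$ and $S$, consider the torus $\Z^2/(L\Z+(S+\ii M)\Z)$. Its sites are even or odd according to the sum of their coordinates. Each plaquette has an even and an odd diagonal. The even diagonals form a square lattice, and the odd ones form its dual. The critical FK model gives a set $\omega$ of even diagonals the weight $\sqrt q^{\,|\omega|}q^{k(\omega)}$, where $k(\omega)$ is the number of clusters. We write $Z^{\rm FK}$ for the sum of these weights.

There are three kinds of configurations. We call $\omega$ \emph{trivial} if all its cycles are contractible, and a \emph{cross} if its cycles generate a homology group of rank two. Otherwise $\omega$ has $j\ge1$ non-contractible clusters, bounded by $2j$ non-contractible interfaces. These interfaces have a common primitive homology class $\pm\lambda$, and we say that $\omega$ has \emph{type} $(\lambda,j)$.

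\subsubsection{The six-vertex model}

A height function $h:\Z^2\to\Z$ is even on even sites and changes by $\pm1$ between neighbours. It belongs to the \emph{sector} $(m,n)$ of the torus if
\[
 h(x+L)=h(x)+2m,\qquad h(x+S+\ii M)=h(x)+2n .
\]
Its weight is $\cw$ to the power of the number of plaquettes of the torus in which $h$ is constant on both diagonals. Let $Z_{m,n}=Z_{m,n}(L,M,S)$ be the total weight of the sector, counting height functions up to additive constants. This is the six-vertex model with $a=b=1$ and $\Delta=-\cos\gamma$. Orienting the FK interfaces produces it \cite{BKW}, as we recall in Section~\ref{sec:FK}.

\subsection{Setting and notation for the scaling limit}

\subsubsection{The transfer matrix}

The symmetric matrix $T$ which adds one row acts on functions of the increments of $h$ along a row. It preserves the subspace $\mathcal H_m$ where these increments sum to $2m$, and it commutes with the cyclic shift $U$. Writing $\Tr_m$ for the trace on $\mathcal H_m$, we have $\sum_nZ_{m,n}=\Tr_m(T^MU^S)$. Let $\Lambda$ be the largest eigenvalue of $T$ on $\mathcal H_0$. The free energy is
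\[
 f=\frac1{2\gamma}\int_\R\frac{\ell(\lambda)\de\lambda}{\cosh(\pi\lambda/\gamma)},\qquad
 \ell(\lambda)=\log\left|\frac{\sinh(\lambda+\ii\gamma)}{\sinh\lambda}\right| .
\]

\subsubsection{The scaling limit}

We let $L\to\infty$ through multiples of $4$, with
\[
 (S+\ii M)/L\to\tau=s+\ii t,\qquad t>0 .
\]
The lattice is rescaled to mesh $\delta=1/L$, and $h$ is extended to a piecewise constant function $h^\delta$. For a smooth vector field $A$, we write $X(A)=\langle\nabla h^\delta,A\rangle$ for the pairing with the distributional gradient. Tori with nearby values of $\tau$ are identified by a real linear map.

\subsection{The compactified free field}

Put $v=2/(\pi g)$. In the sector $(m,n)$, the compactified free field on $\C/(\Z+\tau\Z)$ is the Gaussian field with
\begin{equation}\label{eq:field}
 \E\,e^{\ii X(A)}=\exp\Big(\ii\langle A,a_{m,n}\rangle-\frac v2\|\Pi A\|^2\Big),
 \qquad a_{m,n}=\Big(2m,\frac{2(n-ms)}t\Big).
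\end{equation}
Here $\Pi$ is the orthogonal projection in $L^2$ onto gradients of periodic functions. The weight of the sector is
\begin{equation}\label{eq:Z}
 \cZ_{m,n}(\tau)=\sqrt{\frac gt}\;\frac1{|\eta(\tau)|^2}\,\exp\Big(-\frac{\pi g\,|n-m\tau|^2}{t}\Big),
\end{equation}
where $\eta$ is the Dedekind function. We write homology classes as $\lambda=n-m\tau\in\Z+\tau\Z$, and put $\cZ_\lambda=\cZ_{m,n}(\tau)$ and $[\lambda]=\gcd(m,n)$, with $[0]=0$.

\subsection{The main result}

\begin{theorem}\label{thm:main}
In the scaling limit,
\[
 \sum_{m,n\in\Z}\big|e^{-fLM}Z_{m,n}-\cZ_{m,n}(\tau)\big|\to0 .
\]
In each sector, the variables $X(A)$ converge jointly in law to those of \eqref{eq:field}.
\end{theorem}

Write the joint eigenvalues of $T^2$ and $U^2$ as $e^{2fL-4\pi(E-1/12)/L}$ and $e^{4\pi\ii P/L}$, with $-L/4<P\le L/4$.

\begin{theorem}\label{thm:spec}
Fix $m$. Below any fixed level of $E$ which is not in the list below, the pairs $(E,P)$ on $\mathcal H_m$, counted with multiplicity, converge to
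\[
 \Big(\frac{gm^2}2+\frac{p^2}{2g}+N+\bar N,\;\; mp+N-\bar N\Big),\qquad p\in\Z,\quad N,\bar N\ge0 .
\]
The triple $(p,N,\bar N)$ is counted $\mathfrak p(N)\mathfrak p(\bar N)$ times, where $\mathfrak p(N)$ is the number of partitions of $N$.
\end{theorem}

\begin{theorem}\label{thm:FK}
For $1\le q<4$,
\[
 q^{-LM/4}e^{-fLM}Z^{\rm FK}\to\cZ^{\rm FK}:=\sum_{\lambda}\cZ_\lambda\Big(\cos(2\gamma[\lambda])+\frac{q-1}2(-1)^{[\lambda]}\Big).
\]
The probability of a trivial configuration tends to $\sum_\lambda(-1)^{[\lambda]}\cZ_\lambda/(2\cZ^{\rm FK})$, and that of a cross tends to $q$ times this number. For primitive $\lambda$, the probability of the type $(\lambda,j)$ tends to a limit $\pi_{\lambda,j}$, determined by
\[
 \sum_{j\ge1}\pi_{\lambda,j}\Big(\frac{4\cos^2\theta}q\Big)^j
 =\frac2{\cZ^{\rm FK}}\sum_{k\ge1}\cZ_{k\lambda}\big(\cos2k\theta-(-1)^k\big),\qquad\theta\in\R .
\]
\end{theorem}

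In Section~\ref{sec:field} we show that the Gaussian behaviour of $h$ inside a square persists when the entire lattice configuration around the square is given. This carries the planar theorem over to each sector of the torus. In Section~\ref{sec:weights}, reflection positivity then shows that the ratio of $Z_{m,n}$ to its predicted value behaves like the partition function of a second system. The asymptotics of the single eigenvalue $\Lambda$, together with the exchange of the two axes, force this system to be trivial.

\section{Scaling limit of the height function in each sector}\label{sec:field}

The constants $c,C>0$ may change from line to line, and they do not depend on the mesh. Regions such as $V$, $W$ and $\An$ are macroscopic and fixed.

\subsection{Three known results}

Let $\P$ be the full-plane law of zero slope. It is the limit of the measures with flat boundary conditions, and also that of the balanced torus measures as $M\to\infty$ and then $L\to\infty$.

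\smallskip\noindent\textbf{(A)} \cite{DKLM}. Under $\P$, the field $h^\delta$ modulo constants converges in law, in a local space of negative regularity, to $\sqrt v$ times the Gaussian free field. Thus for compactly supported $A$, the variable $X(A)$ is asymptotically centred Gaussian with variance $v\|\Pi A\|^2$, where $\Pi$ projects onto gradients. The field $A$ may depend on $\delta$ if it converges in $C_c^\infty$.

\smallskip\noindent\textbf{(B)} \cite{DKMO}. With fixed boundary heights, $h$ is positively associated and increasing in these heights. For every $k$ there is $c_k>0$ with the following property. If the boundary heights of a finite region are nonnegative, the region contains $[-2n,2n]^2$, and $n$ is large, then with probability at least $c_k$ this square contains a circuit around $[-n,n]^2$ on which $h\ge k$. This is the annulus circuit theorem of \cite{DKMO}, combined with the monotonicity of $h$ and $|h|$ proved there.

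\smallskip\noindent\textbf{(C)} \cite{Lie,YY}, see also \cite{DGHMT}. Let $N=L/2$ be even, and put $\varphi_a(\lambda)=2\arctan(\tanh\lambda\cot\frac a2)$. There are real numbers $\lambda_1<\dots<\lambda_N$, symmetric about $0$, such that the function
\[
 z(\lambda)=L\varphi_\gamma(\lambda)-\sum_k\varphi_{2\gamma}(\lambda-\lambda_k)
\]
satisfies $z(\lambda_j)=\pi(2j-N-1)$ for all $j$, and $\log\Lambda=\log2+\sum_j\ell(\lambda_j)$.

\subsection{The spin representation}

We use the representation of \cite{GL,GP,Lis}. The \emph{spins} are the values of $h$ modulo $4$. On even sites, we write $\sigma=+$ or $-$ for the values $0$ or $2$. The spins form a Markov field, and they determine $\nabla h$.

Declare the even diagonal of a plaquette open if its two odd spins differ, and closed if its two even spins differ. Otherwise, open it independently with probability $1/\cw$. Let $\xi$ be the set of open edges, and $\xi^*$ the set of odd diagonals of the other plaquettes. Then $h$ is constant on the clusters of $\xi$ and of $\xi^*$. Given the pair $(\sigma,\xi)$, the clusters of $\xi^*$ carry independent uniform spins. Inside an open circuit, the model has flat boundary conditions, whatever lies outside.

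The pair has weight $(\cw-1)^{a}2^{k(\xi^*)}$, where $a$ counts the closed edges with equal spins. Let $\nu$ be the law with weight
\[
 (\cw-1)^{a}\,2^{|\xi|+k(\xi)} .
\]
By Euler's formula, the law of the pair in the plane is $\nu$. For periodic spins on a torus, it is $\nu$ weighted by $2^{-r(\xi)}$, where $r(\xi)\in\{0,1,2\}$ is the rank of the homology of $\xi$.

An open edge is \emph{plus} or \emph{minus} according to $\sigma$. We order pairs by $\sigma$ and by minus $<$ closed $<$ plus. Conditioning on an edge includes conditioning on the spins at its ends. For a rectangular annulus $\An$, let $\Osc(\An)$ be the largest $K\ge0$ such that, for some $k$, the annulus is crossed by a path with $h\le k$ and by a path with $h\ge k+K$. These paths may use diagonal steps.

\begin{lemma}\label{lem:spin}
The law $\nu$ has the following properties, and so does its image under $\sigma\mapsto-\sigma$.
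\begin{enumerate}
\item[(a)] Conditioned on a set of edges, it is positively associated and increasing in the condition.
\item[(b)] Given the pair outside $V$, a fixed polygonal path or circuit in $V$ is followed, within any fixed distance, by a plus path or circuit with probability at least $c$. The constant is invariant under scaling.
\item[(c)] If $W\Subset V$, the laws of the pair in $W$ under two conditions outside $V$ have bounded densities with respect to each other.
\item[(d)] Let $\mathsf S\subset\mathsf S'$ be sets of edges. Suppose that, given that $\mathsf S$ is plus, plus circuits separate $\mathsf S'\setminus\mathsf S$ from $W$ with probability at least $1-\eps$. Then conditioning on $\mathsf S$ or on $\mathsf S'$ being plus gives laws of the spins in $W$ at total variation distance at most $\eps$.
\item[(e)] If $\An\Subset V$, then given the pair outside $V$, we have $\Osc(\An)\ge K$ with probability at most $Ce^{-cK}$.
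\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $2^{k(\xi)}$ as a sum over Ising spins $\varsigma$ which are constant on clusters, and sum over $\xi$. The weight of $\sigma$ becomes $w(\{\sigma=+\})\,w(\{\sigma=-\})$, where
\[
 w(B)=\sum_{\varsigma\in\{\pm1\}^B}\ \prod_{xy\subset B}(\cw+\varsigma_x\varsigma_y).
\]
Conditioned edges are omitted from the product, and the open ones identify their ends. By the Griffiths inequalities and $\cw\ge1$, the ratio $w(B\cup\{x\})/w(B)$ increases with $B$ and with the identifications. So Holley's criterion applies to $\sigma$. Given $\sigma$, the plus and minus edges are independent FK Ising configurations on $\{\sigma=+\}$ and $\{\sigma=-\}$. They are positively associated and monotone in these sets and in the identifications. This proves (a).

(b) By (a), it suffices to produce a plus circuit around the middle of a square when all edges outside the square are minus. We can then join finitely many such circuits. Take the boundary height to be $2$. By (B), a circuit with $h\ge5$ appears with probability at least $c$. The boundary between the odd sites with $h\ge5$ and those with $h\le3$ consists of open edges at height $4$, so it contains the required circuit.

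(c) Take $W\Subset V'\Subset V$. Let $\nu^x$ be the law under a condition $x$ outside $V$, and $\nu^\pm$ the laws with all edges outside $V'$ plus or minus. By (a), the density of $\nu^+$ with respect to $\nu^x$ on $W$ is increasing. Its extreme values are therefore attained when $W$ is all plus or all minus. Conditioning on the outermost plus circuits which separate $W$ from $\partial V'$, and using (a) and (b), gives $\nu^x(W\text{ plus})\ge c\,\nu^+(W\text{ plus})$. In the same way, $\nu^+(W\text{ minus})\ge c\,\nu^-(W\text{ minus})\ge c\,\nu^x(W\text{ minus})$.

(d) Build an increasing coupling by revealing edges outwards from $\mathsf S'\setminus\mathsf S$, never passing through an edge which is plus in the smaller configuration. If this stops before $W$, the revealed region is enclosed by circuits which are plus in both configurations. The spins outside them can then be taken equal.

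(e) If $\Osc(\An)\ge K$, then $\An$ is crossed by open paths at $K/2-C$ different even heights. Each of these crosses one of the four sides of $\An$ in the short direction. Hence one side is crossed at two heights differing by $K/4-C$, and so at all even heights between them. These crossings alternate in sign. Reveal the two outermost plus crossings of this side. By (a) and (b), they are joined by a plus path with conditional probability at least $c$, and then no minus crossing lies between them. Otherwise, reveal the two outermost minus crossings between them, and repeat.
\end{proof}

By (b) and (d), the full-plane law of the spins does not depend on the choice of flat boundary conditions. We also denote it by $\P$.

We call a sequence of measures $\Q$ of bounded total mass \emph{tame} in $V$ if the spins have the six-vertex conditional laws in $V$, and if $\Osc(\An)$ is tight for every $\An\Subset V$. By (e), $\P$ is tame. It remains tame in $V$ when edges outside $V$ are conditioned to be plus.

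\subsection{Estimates on the torus}

Let $T_\alpha$ be the transfer matrix with the additional factor $e^{\ii\alpha d/2}$, where $d=\pm1$ is the vertical increment of $h$ in column $0$. It is Hermitian. For $S=0$, we have $\Tr_mT_\alpha^M=\sum_ne^{\ii\alpha n}Z_{m,n}$. For an event $E$, let $Z(E)$ be its weight, summed over all sectors.

\begin{lemma}\label{lem:torus}
The measures $\Lambda^{-M}Z(\cdot)$ have bounded mass, locally uniformly in $\tau$. They are tame in every square of side $\min(1,t)/4$. Moreover, for $t=M/L\ge1$ and large $L$, the numbers $z_\alpha=\Lambda^{-M}\Tr_0T_\alpha^M$ satisfy
\begin{equation}\label{eq:gap}
 z_0\ge1,\qquad z_0+z_\pi\le1+Ce^{-ct},\qquad z_\alpha\le C\big(|\cos\alpha|^{ct}+e^{-ct}\big).
\end{equation}
\end{lemma}

\begin{proof}
First let $S=0$. The spins are periodic exactly when $m$ and $n$ are even, and each gradient configuration has two lifts to spins. Let $Z^{\rm per}(M)$ and $\P_M$ be the partition function and the law of the periodic spins. Then
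\begin{equation}\label{eq:per}
 Z^{\rm per}(M)\,\E_M e^{\ii\alpha n}=\sum_{m\text{ even}}\big(\Tr_mT_\alpha^M+\Tr_mT_{\alpha+\pi}^M\big),
\end{equation}
and all terms on the right are nonnegative.

By Lemma~\ref{lem:spin}(b), except with probability $Ce^{-ct}$ there are at least $ct+2$ horizontal open circuits of alternating signs. On this event, $m=0$ and $r(\xi)=1$. Letting $M\to\infty$ shows that no eigenvalue in \eqref{eq:per} has modulus greater than $\Lambda$. Hence $Z^{\rm per}(2M)\le\Lambda^MZ^{\rm per}(M)$.

Let $E_y$ be the event that the row of plaquettes at height $y$ is plus. Cutting along such rows gives
\[
 \frac{Z^{\rm per}(M)^2}{Z^{\rm per}(2M)}=\frac{\P_{2M}(E_0\cap E_M)}{\P_M(E_0)^2}.
\]
Consider the band of height about $M/2$ centred on the row, and let $p$ be the $\nu$-probability of $E_0$ when everything outside the band is plus. Under any condition outside the band, the probability of $E_0$ lies between $bp$ and $p$. Here $b$ is a lower bound for the probability of a plus circuit on each side of the row within the band. We can take $b>0$ for each $t$, and $b=1-Ce^{-ct}$ for large $t$.

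The factor $2^{-r(\xi)}$ changes the displayed ratio by a bounded factor. For large $t$ this factor is $1+O(e^{-ct})$, since $r(\xi)=1$ with high probability, also given $E_0$ and $E_M$. It follows that $Z^{\rm per}(M)\le C(t)\Lambda^M$, with $C(t)=1+O(e^{-ct})$ for large $t$. This proves the second bound in \eqref{eq:gap}, and the first is obvious.

Between consecutive non-contractible clusters of $\xi$ with opposite signs, $h$ changes by $\pm2$. The sign is determined by the spin of the cluster of $\xi^*$ between them. Given the pair, $n$ is thus a sum of at least $ct$ independent signs, except with probability $Ce^{-ct}$. Now \eqref{eq:per} gives the third bound.

To treat all sectors and all $S$, let $E$ be an event for $\nabla h$ in a square of side $\min(1,t)/4$. Cut the torus into two horizontal cylinders of equal height, one of which contains the square. The Cauchy--Schwarz inequality gives
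\[
 Z(E)^2\le Z'(E\cap\theta E)\,Z',
\]
where the prime refers to $S=0$, the symbol $Z'$ alone denotes the total weight, and $\theta$ exchanges the two cylinders by reflection.

Let $K(u,u',d)$ be the weight of $E$ in one cylinder, given the increments $u,u'$ along its boundary rows and the height difference $d$ between them. Then
\[
 \sum_n(-1)^nZ'(E\cap\theta E,\,n)=\sum_{u,u'}\Big|\sum_d\ii^dK(u,u',d)\Big|^2\ge0 .
\]
So $Z'(E\cap\theta E)\le2Z'(E,\ n\text{ even})$. Repeating both steps with vertical cylinders, within the sectors of even $n$, makes $m$ even as well. The same positivity gives $Z'\le2Z^{\rm per}(M)$. Altogether,
\[
 Z(E)\le C(t)\,\Lambda^M\,\P_M(E)^{1/4}.
\]
The remaining claims follow from Lemma~\ref{lem:spin}(e).
\end{proof}

\subsection{Local absolute continuity}

\begin{lemma}\label{lem:ac}
Let $W$ be a finite union of disjoint closed rectangles or rectangular rings, and let $\Q$ be tame in a neighbourhood $V$ of $W$. Let $u$ and $\zeta$ denote the spins in $W$ and outside $V$. Suppose that events $E$ for $(u,\zeta)$ have vanishing measure under the product of the $\P$-law of $u$ and the $\Q$-law of $\zeta$. Then $\Q(E)\to0$.

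In particular, events in $W$ of vanishing $\P$-probability have vanishing $\Q$-measure, and the density $\Q(u\mid\zeta)/\P(u)$ is tight under $\Q$.
\end{lemma}

\begin{proof}
Let $\An\Subset V$ be an annulus, and $O$ the event that it contains an open circuit around its hole. We first show that, for events $E$ determined outside $\An$,
\begin{equation}\label{eq:remove}
 \Q(E\cap O)\to0\quad\Longrightarrow\quad\Q(E)\to0 .
\end{equation}
Split $\An$ into concentric annuli $\An_1,\dots,\An_4$, from the inside out. Let $k$ be the least number such that $\An_4$ contains a circuit with $h\le k$. Let $G_K$ be the event that both $\An_1$ and $\An_3$ contain circuits with $h\ge k-K$.

If $O$ fails, then $\An$ is crossed by a path of $\xi^*$, on which $h$ has a constant value $k'$. By planar duality, each $\An_i$ then contains circuits with $h\le k'+\Osc(\An_i)$ and with $h\ge k'-\Osc(\An_i)$. Hence $\Q(O^c\setminus G_K)$ is uniformly small for large $K$.

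On $G_K$, condition on the innermost circuit in $\An_1$ and the outermost circuit in $\An_3$ with $h\ge k-K$, and on all heights beyond them. By (B), a circuit with $h\ge k+3$ appears in $\An_2$ with conditional probability at least $c_K>0$. An open circuit then separates it from the circuit with $h\le k$ in $\An_4$. Thus $\Q(E\cap G_K)\le\Q(E\cap O)/c_K$, and \eqref{eq:remove} follows.

Now place two separated annuli in $V\setminus W$ along each boundary component of $W$. Let $O'$ be the event that all of them contain open circuits. Condition on the circuits farthest from $W$ in the annuli farther from $W$, and on everything beyond these circuits. The remaining region has flat boundary conditions. By Lemma~\ref{lem:spin}(c), the probability that the farthest circuits in the other annuli have given positions and signs is at most $C$ times the same probability under $\P$. Given these circuits, the law of $u$ is the same as under $\P$. Therefore $\Q(u,O'\mid\zeta)\le C\,\P(u)$, and so $\Q(E\cap O')\to0$. Remove the circuits one at a time by \eqref{eq:remove}.

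For the last assertion, take $E$ to be the event that the density exceeds $K_\delta$, where $K_\delta\to\infty$ arbitrarily slowly.
\end{proof}

\subsection{Analytic continuation in the position of an observable}

The law $\P$ is reflection positive in every horizontal, vertical or diagonal line through sites. For the first two kinds, this is the Markov property in symmetric finite domains. A diagonal line also cuts plaquettes. Given the spins on the line, such a plaquette couples its other two spins through the identity matrix or through $\left(\begin{smallmatrix}\cw&1\\1&\cw\end{smallmatrix}\right)$, and both are positive.

We use the Osterwalder--Schrader Hilbert space of such a line, with norm $\|F\|^2=\E[F\,\overline{\theta F}]$, where $\theta$ is the reflection \cite{GJ}. Even translations along the line act on it as unitaries, and those normal to it as positive contractions. Multiplication by a function $Y$ with $|Y|\le1$ supported in a strip, followed by translation across the strip, acts as a contraction $T_Y$.

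The next lemma is a lattice version of the Reeh--Schlieder theorem \cite{RS}. The use of the joint spectrum of the two translations is in the spirit of \cite{DKLM}.

\begin{lemma}\label{lem:RS}
Let $Y,F_+,F_-$ be functions of the spins, bounded by $1$ and supported in a fixed bounded set. They may depend on $\delta$. Suppose that $Y$ is supported in $\{|y|\le a\}$ and $F_\pm$ in $\{\pm y\ge a'\}$, where $a'>a$. Suppose also that $\E[Y\,\overline{\theta Y}]\to0$ for the reflection in some vertical line to the right of the support of $Y$. Then $\E[YF_+F_-]\to0$. The same holds with the axes exchanged.
\end{lemma}

\begin{proof}
In the Hilbert space of a horizontal line, write the translations as $e^{-yH}$ and $e^{\ii xP}$, with $x,y\in2\delta\Z$ and $|P|\le\pi/(2\delta)$. Let $|F|\le1$ be supported on one side of the line, within a fixed distance $w$ of the origin. We claim that for every $b>0$ there is $c>0$ such that
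\begin{equation}\label{eq:cone}
 \limsup_{\delta\to0}\big\|1_{\{|P|>K\}}\,e^{-bH}F\big\|\le Ce^{-cK}\qquad\text{for all }K .
\end{equation}

Let $\mu_\delta$ be the joint spectral measure of $(H,P)$ in the vector $F$. The function
\[
 \phi_\delta(x,y)=\int e^{-yH+\ii xP}\de\mu_\delta
\]
is the correlation of $F$ with a translate of its mirror image. Put $u=(y+x)/2$ and $u'=(y-x)/2$. For $u>2w$, a diagonal line separates the two supports, so $\phi_\delta$ is a matrix element of a power of a positive contraction. It therefore extends to a holomorphic function of $u$ on $\{\operatorname{Re}u>2w\}$, bounded by $1$. The same holds for $u'$.

Hence the functions $\phi_\delta$ are equicontinuous where $u,u'>2w$, and any subsequential limit $\phi$ has the same two extensions. Apply Bernstein's theorem on separately analytic functions \cite{JP} at scale $y$. It gives $c_0>0$ such that, for all large $y$, the function $\phi(\cdot,y)$ is holomorphic in $\{|x|<2c_0y\}$ and bounded there by an absolute constant.

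Equicontinuity at $x=0$ makes the measures $e^{-yH}\mu_\delta$ tight in $P$. Along a subsequence, $\mu_\delta$ thus converges on sets of bounded $H$ to a measure $\mu$, and $\phi=\int e^{-yH+\ii xP}\de\mu$ for large $y$. A characteristic function which is holomorphic in a disc is given there by the same integral. So $\int e^{-y(H-c_0|P|)}\de\mu\le C$ for all large $y$, which means that $H\ge c_0|P|$ holds $\mu$-almost everywhere. Splitting according to whether $H\le c_0K/2$ now gives \eqref{eq:cone}.

Let $Y_x$ be the translate of $Y$ by $x$ to the left. With $b>0$ fixed by $a'-a$, we have
\[
 G_\delta(x):=\E[Y_xF_+F_-]=\big\langle e^{-bH}\tilde F_+,\;e^{\ii xP}\,T_Y\,e^{-\ii xP}e^{-bH}\tilde F_-\big\rangle ,
\]
where $\tilde F_\pm$ are suitable translates of $\overline{\theta F_+}$ and $F_-$. Project both vectors onto $\{|P|\le K\}$. This replaces $G_\delta$ by an entire function bounded by $e^{2K|\operatorname{Im}x|}$. By \eqref{eq:cone}, the error on the real line is at most $Ce^{-cK}+o(1)$.

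Along a subsequence, these entire functions converge for every integer $K$ to limits $G^K$. Moreover, $|G^{K+1}-G^K|\le Ce^{-cK}$ on $\R$. By the Phragm\'en--Lindel\"of principle, $G^K$ converges in a strip around $\R$ to a holomorphic function $G$, and $G_\delta\to G$ on $\R$.

For large $x$, the support of $F_+F_-$ lies beyond the translated vertical line. Then $|G_\delta(x)|^2\le\E[Y\,\overline{\theta Y}]\to0$. So $G$ vanishes on a half-line, and hence $G(0)=0$.
\end{proof}

\subsection{Conditioning on the outside of a square}

Let $B$ be a square, and let $\psi$ and $A$ be a smooth function and a smooth vector field supported in its interior. Consider the bounded observable
\begin{equation}\label{eq:Y}
 \begin{gathered}
 Y=e^{\ii X(A+\nabla\psi)}-\kappa(A,\psi)\,e^{\ii X(A)},\\
 \kappa(A,\psi)=\exp\Big(-\frac v2\|\nabla\psi\|^2-v\langle A,\nabla\psi\rangle\Big).
 \end{gathered}
\end{equation}
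By (A), we have $\E[Ye^{\ii X(A')}]\to0$ for every $A'$ supported outside $B$. In particular, $\E[Y\,\overline{\theta Y}]\to0$ for the reflection in any horizontal or vertical line which misses $B$.

\begin{proposition}\label{prop:local}
If $B'$ is a larger square with the same centre, then the conditional expectation of $Y$ under $\P$, given all spins outside $B'$, tends to $0$ in $L^1$.
\end{proposition}

\begin{proof}
Scale so that $B=[-1,1]^2$, and normalize so that $|Y|\le1$. Choose $1<a<b$ such that $[-b,b]^2$ lies in the interior of $B'$. For small $0<\eps\ll\rho$, consider the four rectangles
\[
 [-a+\eps,a-\eps]\times\pm[b-\rho,b+\rho],\qquad \pm[a+\eps,b+\rho]\times[-b-\rho,b+\rho].
\]
Let $W_1,\dots,W_4$ be these rectangles enlarged by $\eps/4$ on each side. The first two lie above and below $B$. Let $u_i$ denote the spins in $W_i$, and put $u=(u_1,\dots,u_4)$.

\smallskip\emph{Step 1: products.} For uniformly bounded functions $F_i(u_i)$, we have
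\begin{equation}\label{eq:prod}
 \E[YF_1F_2F_3F_4]\to0 .
\end{equation}
Indeed, put $Y'=YF_1F_2$, and let $\theta$ be the reflection in a horizontal line above $W_1$. Lemma~\ref{lem:RS}, with $F_+=F_1\overline{\theta Y'}$ and $F_-=F_2$, gives $\E[Y'\,\overline{\theta Y'}]\to0$. Now $Y'$ is supported in a vertical strip which separates $W_3$ from $W_4$. A second application of the lemma, with the axes exchanged, gives \eqref{eq:prod}.

\smallskip\emph{Step 2: general functions of $u$.} We show that $\E[Y\mid u]\to0$ in $L^1$. Take disjoint neighbourhoods of the $W_i$ which avoid $B$, and let $\zeta$ be the spins outside them. The $u_i$ are independent given $\zeta$. By Lemma~\ref{lem:ac}, the densities $K_i(u_i,\zeta)=\P(u_i\mid\zeta)/\P(u_i)$ are tight. Let $\mu$ be the product of the laws of the $u_i$, and define
\[
 G(u)=\E_\zeta\Big[Y\prod_iK_i(u_i,\zeta)\Big].
\]
Then $G\de\mu=\E[Y\mid u]\de\P$. Let $G_K$ be the same expression with $K_i1_{\{K_i\le K\}}$ in place of $K_i$. We have $|G_K|\le K^4$ and
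\[
 \int|G-G_K|\de\mu\le\P\big(\max_iK_i>K\big).
\]

Every monomial in $G_K$ and $\overline{G_K}$ is an average of products as in \eqref{eq:prod}. Since the $F_i$ there are arbitrary sequences, \eqref{eq:prod} is uniform in them. By the Weierstrass theorem, $\int G\,\chi(G_K)\de\mu\to0$ for every continuous $\chi$. Taking $\chi(z)=\bar z/(|z|+1/K)$ yields
\[
 \int|G|\de\mu\le1/K+2\,\P\big(\max_iK_i>K\big)+o(1).
\]
Let $K\to\infty$.

\smallskip\emph{Step 3: closing the four gaps.} Call the squares of half-side $\rho$ centred at $(\pm a,\pm b)$ the \emph{plugs}. Let $\Q'$ be $\P$ conditioned on the plugs being plus. Let $\Q$ be $\P$ conditioned only on the parts of the plugs outside the corridors $\{|x\mp a|<\eps\}$ being plus. These parts lie inside the $W_i$.

Under $\Q'$, the plugs and the boundary of $[-b,b]^2$ enclose $B$. The conditional expectation of $Y$, given everything on and beyond this barrier, is therefore a function $\Gamma$ of the spins on $\partial[-b,b]^2$ outside the plugs. In particular, $\Gamma$ is a function of $u$, and $|\Gamma|\le1$.

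By the Markov property, the conditional expectation of $Y$ given $u$ is the same function under $\Q$ as under $\P$. It depends only on the spins in thin rings along the boundaries of the $W_i$, and $\Q$ is tame near these rings. By Step~2 and Lemma~\ref{lem:ac}, we get $\E_\Q[Y\overline\Gamma]\to0$.

Under $\Q$, except with probability $C(\eps/\rho)^c$, both ends of the corridor in each plug are surrounded by plus circuits within distance $\rho/2$. Together with the two plus halves of the plug, these circuits enclose the corridor. Lemma~\ref{lem:spin}(d) therefore gives
\[
 \E_{\Q'}|\Gamma|^2=\E_{\Q'}[Y\overline\Gamma]=\E_\Q[Y\overline\Gamma]+O\big((\eps/\rho)^c\big).
\]
Neither $\Q'$ nor $\Gamma$ depends on $\eps$, so $\E_{\Q'}|\Gamma|^2\to0$.

Finally, let $|F|\le1$ be any function of the spins outside $B'$. Under $\P$, except with probability $C\rho^c$, plus circuits separate the plugs from $B$ and from the outside of $B'$. By Lemma~\ref{lem:spin}(d) again,
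\[
 |\E[YF]|\le|\E_{\Q'}[YF]|+C\rho^c\le\E_{\Q'}|\Gamma|+C\rho^c .
\]
Let $\delta\to0$ and then $\rho\to0$.
\end{proof}

\subsection{The field on the torus}

\begin{proposition}\label{prop:sector}
The sector $(m,n)$ is tight under the measures $\Lambda^{-M}Z(\cdot)$. In each sector, the difference between the characteristic function of $X(A)$ and \eqref{eq:field}, multiplied by $\Lambda^{-M}Z_{m,n}$, tends to $0$.
\end{proposition}

\begin{proof}
By a partition of unity, $X(A)$ is a finite sum of variables supported in small squares. These are tight by (A) and Lemmas~\ref{lem:torus} and \ref{lem:ac}. Constant fields $A$ determine the sector, so it is tight as well.

Let $\Phi(A)$ be the integral of $e^{\ii X(A)}$ over the sector $(m,n)$ against $\Lambda^{-M}Z(\cdot)$. Let $\psi$ be supported inside a small square $B$, and let $B'$ be slightly larger. Decompose $A=A_1+A_2+A_3$ as follows. The field $A_1$ is supported inside $B$ and equals $A$ near the support of $\psi$. The field $A_2$ is supported outside $B'$. The remainder $A_3$ is supported in a thin shell, and its $L^2$ norm is as small as we wish.

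Form $Y$ from $A_1$ and $\psi$ as in \eqref{eq:Y}. Its conditional expectation given the outside of $B'$ is the same function of the spins along $\partial B'$ on the torus as in the plane. By Proposition~\ref{prop:local} and Lemma~\ref{lem:ac}, it tends to $0$ on the torus. The sector and $X(A_2)$ are determined outside $B'$. Hence
\[
 \Phi(A_1+A_2+\nabla\psi)-\kappa(A,\psi)\,\Phi(A_1+A_2)\to0 .
\]
Apply Lemma~\ref{lem:ac} in one fixed square containing all the shells. Together with (A) and a diagonal argument, it shows that $X(A_3)$ tends to $0$ in measure as $\delta\to0$ and then $\|A_3\|\to0$. So $\Phi(A+\nabla\psi)-\kappa(A,\psi)\Phi(A)\to0$.

This says that $\Phi(A)\exp(\frac v2\|\Pi A\|^2)$ is asymptotically unchanged when $\nabla\psi$ is added to $A$. By a partition of unity, the same holds for every smooth periodic $\psi$. We may thus subtract $\Pi A$ and assume that $A$ is divergence free. In that case, $X(A)=\langle A,a_{m,n}\rangle+o(1)$ is deterministic.
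\end{proof}

\section{Scaling limit of the weights of the sectors}\label{sec:weights}

\subsection{The leading eigenvalue}

The following asymptotics have long been known in physics. The integral equation and the antisymmetry argument in the proof are those of \cite{DdV,KBP}. We work on the real axis, where the necessary bounds are elementary.

\begin{proposition}\label{prop:bethe}
As $L\to\infty$ through multiples of $4$, we have $\log\Lambda=fL+\frac{\pi}{6L}+o(1/L)$.
\end{proposition}

\begin{proof}
With the notation of (C), put
\[
 \Theta(\lambda)=z(\lambda)-2\pi\#\{j:\lambda_j<\lambda\}+\pi N .
\]
This function is odd and jumps from $\pi$ to $-\pi$ at each $\lambda_j$. It decays exponentially at infinity, because $z(\pm\infty)=\pm\pi N$. With $K=\varphi_{2\gamma}'/2\pi$, the definition of $z$ reads $z=L\varphi_\gamma-K*(z-\Theta)$. We have the Fourier transforms
\[
 \widehat{\varphi_a'}(k)=\frac{2\pi\sinh\frac{(\pi-a)k}2}{\sinh\frac{\pi k}2},\qquad
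 \hat\ell(k)=\frac{2\pi\sinh\frac{\gamma k}2\sinh\frac{(\pi-\gamma)k}2}{k\sinh\frac{\pi k}2}.
\]
Solving for $z$ gives
\[
 z=z_0+w,\qquad z_0(\lambda)=L\arctan\sinh\frac{\pi\lambda}\gamma,\qquad w=G*\Theta,
\]
where
\[
 \hat G(k)=\frac{\hat K(k)}{1+\hat K(k)}=\frac{\sinh\frac{(\pi-2\gamma)k}2}{\sinh\frac{(\pi-\gamma)k}2}\cdot\frac1{2\cosh\frac{\gamma k}2}.
\]
Both factors are transforms of positive functions. So $G$ is a positive even Schwartz function, and $\|G\|_1=\hat G(0)<1/2$.

Since $z_0$ is increasing, comparison with the neighbouring roots, or with $\pm\infty$, gives
\[
 \|\Theta\|_\infty\le\pi+2\|w\|_\infty\le\pi+2\|G\|_1\|\Theta\|_\infty .
\]
Thus $\Theta$, $w$ and all derivatives of $w$ are bounded uniformly in $L$. On a fixed compact set, $z'$ is then of order $L$, and $\Theta=\{z\}$ is the representative of $z$ modulo $2\pi$ in $(-\pi,\pi)$. Put $\mathsf B=\Theta^2/2-\pi^2/6$. By rapid oscillation, both $\Theta$ and $\mathsf B$ tend to $0$ weakly-$*$ in $L^\infty(\R)$. Hence $w\to0$ locally uniformly with all derivatives. Note also that $\mathsf B$ is continuous and that $\de\mathsf B=\Theta\de z$.

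We have $\sum_j\ell(\lambda_j)=\frac1{2\pi}\int\ell\,\de(z_0+w-\Theta)$, and the Fourier transforms give $\ell-G*\ell=\log|\coth\frac{\pi\lambda}{2\gamma}|$. An integration by parts now yields
\begin{equation}\label{eq:Lambda}
 \log\Lambda=fL+\log2-\frac1{\pi L}\int_0^\infty\Theta\,\chi\,(z'-w')\de\lambda,\qquad\chi=\coth\frac{\pi\lambda}\gamma .
\end{equation}

The term with $w'$ in the integral tends to $0$. To see this, split $\chi=(\chi-1)+1$. The function $\chi-1$ is integrable at infinity. Near $0$, the integrals $\int_0^x\Theta\de\lambda/\lambda$ are uniformly bounded by oscillation, and $w'\to0$ in $C^1$. So the first part tends to $0$. The second part is
\[
 \int_0^\infty\!\!\int_\R\Theta(\lambda)\,G'(\lambda-\lambda')\,\Theta(\lambda')\de\lambda'\de\lambda .
\]
The region $\lambda'>0$ contributes nothing, since $G'$ is odd. On the remaining quadrant the kernel is integrable, so the weak convergence of $\Theta$ applies.

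For the term with $z'$, take a smooth function $\beta$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. Write
\[
 \chi=L'\,\frac{\beta(z/L)}z+\tilde\chi,\qquad L'=\frac\gamma\pi z'(0)=L+o(1).
\]
The function $\tilde\chi$ is smooth, with $\tilde\chi(0)=0$ and $\tilde\chi(\infty)=1$, and $\tilde\chi'$ converges in $L^1$ as $L\to\infty$. The Fourier series of $\{z\}$ gives
\[
 \int_0^\infty\{z\}\,\beta(z/L)\,\frac{\de z}z=\pi\log2+O(L^{-2}),
\]
while
\[
 \int_0^\infty\Theta\tilde\chi\de z=\big[\mathsf B\tilde\chi\big]_0^\infty-\int_0^\infty\mathsf B\tilde\chi'\de\lambda=-\frac{\pi^2}6+o(1).
\]
So the integral in \eqref{eq:Lambda} equals $\pi L\log2-\pi^2/6+o(1)$.
\end{proof}

\subsection{Dividing by the free field}

Define
\[
 R_{m,n}(L,M,S)=\frac{e^{-fLM}Z_{m,n}(L,M,S)}{\cZ_{m,n}((S+\ii M)/L)}\ \ge0 .
\]
These ratios are bounded in the scaling limit, by Lemma~\ref{lem:torus} and Proposition~\ref{prop:bethe}. Our goal is to show that they tend to $1$. If $p_t$ denotes the centred Gaussian density of variance $vt$, then
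\begin{equation}\label{eq:factor}
 \cZ_{m,n}(\tau)=e^{\pi t/6-\pi gm^2t}\cdot2p_t(2n-2ms)\prod_{k\ge1}|1-e^{2\pi\ii k\tau}|^{-2}.
\end{equation}

\begin{lemma}\label{lem:psd}
Fix $m$ and finitely many integers $n_i$. Let $M_i,S_i$ be even, with $M_i/L\to t_i>0$ and $S_i/L\to s_i$. Then every subsequential limit of the matrix
\[
 \big(R_{m,\,n_i-n_j}(L,\,M_i+M_j,\,S_i-S_j)\big)_{i,j}
\]
is positive semidefinite.
\end{lemma}

\begin{proof}
Consider the cylinder with rows $0,\dots,M_i$, on which $h$ has horizontal period $2m$. Let $F_i$ be a bounded function of $\nabla h$ on it. Let $K_i(u,u',d)$ be the weighted sum of $F_i$ over the configurations satisfying three conditions: the bottom row has increments $u$; the top row, read from column $S_i$, has increments $u'$; and $h(S_i,M_i)-h(0,0)=2n_i+d$.

The matrix $\sum_{u,u',d}K_i\overline{K_j}$ is positive semidefinite. Its entry is obtained by gluing cylinder $i$ to the mirror image of cylinder $j$. It therefore equals
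\begin{equation}\label{eq:glue}
 Z_{m,n_i-n_j}(L,M_i+M_j,S_i-S_j)\;\E[F_i\overline{F_j}],
\end{equation}
with the expectation taken in this sector of this torus.

We evaluate the expectation for the free field. Let $\phi,\phi'\in\C^K$ be the Fourier modes $1,\dots,K$ of $h-2mx$ on the bottom and top circles, the latter read from $s_i$. Let $D$ be the mean of $h(s_i+x,t_i)-h(x,0)-2n_i$ over $0\le x\le1$. After gluing, $(\phi,\phi',D)$ is the same for both cylinders.

Under \eqref{eq:field}, the different modes are independent. The zero mode is a Brownian bridge with variance $v$ per unit height. The mode $k$ is a complex Ornstein--Uhlenbeck process of rate $2\pi k$, made periodic. Let $o_i(\phi,\phi')$ be the transition density of these $K$ processes over time $t_i$ with respect to their stationary law, with the mode $k$ of $\phi'$ rotated according to $s_i$. Put
\[
 \varrho_i(\phi,\phi',D)=o_i(\phi,\phi')\,p_{t_i}(D+2n_i-2ms_i)>0 .
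\]
The joint density of $(\phi,\phi',D)$, with respect to a reference measure which does not depend on $i$ and $j$, is $\varrho_i\varrho_j/\mathcal N_{ij}$. The normalizing constant is a trace of the Ornstein--Uhlenbeck semigroup times a Gaussian density:
\[
 \mathcal N_{ij}=p_t(2n-2ms)\prod_{k=1}^K|1-e^{2\pi\ii k\tau}|^{-2},
\]
where $n=n_i-n_j$ and $\tau=s+\ii t=s_i-s_j+\ii(t_i+t_j)$.

Choose a continuous function $\chi\ne0$ of compact support, and take $F_i=\chi/\varrho_i$. Then $\E[F_i\overline{F_j}]$ is a positive constant divided by $\mathcal N_{ij}$.

On the lattice, we evaluate $F_i$ on approximations of $(\phi,\phi',D)$ by variables $X(A)$, with $A$ smooth and supported inside cylinder $i$. By Proposition~\ref{prop:sector}, we can pass to the limit in \eqref{eq:glue}, divided by $\Lambda^{M_i+M_j}$. We then remove the smoothing and let $K\to\infty$. By \eqref{eq:factor} and Proposition~\ref{prop:bethe}, the resulting matrix differs from the one in the statement by factors of the form $c_ic_j$ with $c_i>0$.
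\end{proof}

\subsection{The sectors with $m=0$}

First let $S=0$. We have $Z_{m,n}=\frac1{2\pi}\int_{-\pi}^\pi e^{-\ii\alpha n}\Tr_mT_\alpha^M\de\alpha$. By Lemma~\ref{lem:torus}, the ratios are therefore locally equicontinuous in $t=M/L$. Along a subsequence of $L$, they converge locally uniformly to functions $R_{m,n}(t)$. The constants below are the same for all such subsequences.

By Lemma~\ref{lem:psd}, the function $R_{0,n}(t)$ is positive definite on the semigroup $(0,\infty)\times\Z$. In particular, $R_{0,0}$ is log-convex. By \eqref{eq:gap} it is $O(\sqrt t)$ at infinity, so it is nonincreasing. The representation theorem for such functions \cite{BCR} gives a positive measure $\mu$ on $[0,\infty)\times(-\pi,\pi]$ with
\[
 R_{0,n}(t)=\int e^{-tx+\ii Jn}\de\mu(x,J).
\]
Sum over $n$, using the tightness of the sector and Poisson summation. The limits of the numbers $z_\alpha$ are
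\begin{equation}\label{eq:theta}
 \begin{gathered}
 z_\alpha(t)=\prod_{k\ge1}(1-e^{-2\pi kt})^{-2}\int e^{-tx}\,\vartheta_t(J+\alpha)\de\mu(x,J),\\
 \vartheta_t(J)=\sum_{p\in\Z}e^{-t(J+2\pi p)^2/(4\pi g)} .
 \end{gathered}
\end{equation}

Compare this with \eqref{eq:gap} as $t\to\infty$. The first two bounds show that $\mu$ has mass exactly $1$ at $(0,0)$, and no other mass within a fixed distance of $(0,0)$ or $(0,\pi)$. The third bound, with $\alpha=-J$, shows that $x\ge c$ at every point $(x,J)$ of the support for which $J$ is at a fixed positive distance from $0$ and $\pm\pi$. Hence $\mu-\delta_{(0,0)}$ is a positive measure supported in $\{x\ge c\}$. As $R_{0,0}(1)\le C$, we get
\begin{equation}\label{eq:long}
 R_{0,0}(t)\ge1\quad(t>0),\qquad R_{0,0}(t)\le1+Ce^{-ct}\quad(t\ge1).
\end{equation}

Now exchange the axes. The identity $|\eta(\ii/t)|^2=t|\eta(\ii t)|^2$ gives
\begin{equation}\label{eq:modular}
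 R_{m,n}(L,M,0)=R_{n,m}(M,L,0).
\end{equation}
For $t\le1$, choose $M\sim tL$ divisible by $4$, and apply \eqref{eq:long} to rows of length $M$. This gives $R_{0,0}(t)\le1+Ce^{-c/t}$. So $R_{0,0}$ is nonincreasing, at least $1$, and tends to $1$ as $t\to0$. It is therefore identically $1$. Consequently $\mu=\delta_{(0,0)}$, and $R_{0,n}(t)=1$ for all $n$ and $t$.

\subsection{The other sectors}

The last conclusion holds along every subsequence. By \eqref{eq:modular}, we also have $R_{m,0}(t)=1$ for all $m$ and $t$. The representation of $R_{m,n}(t)$ then reduces to
\[
 R_{m,n}(t)=\int e^{\ii Jn}\de\mu_m(J)
\]
for a probability measure $\mu_m$ on $(-\pi,\pi]$. As in \eqref{eq:theta},
\begin{equation}\label{eq:m}
 \lim\Lambda^{-M}\Tr_mT^M=e^{-\pi gm^2t}\prod_{k\ge1}(1-e^{-2\pi kt})^{-2}\int\vartheta_t(J)\de\mu_m(J).
\end{equation}
The left side is a limit of sums $\sum_je^{-tE_j}$ which are bounded for each $t>0$. It is thus a sum of the same form, with $E_j\to\infty$ and integer multiplicities.

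Let $J_0$ be the minimum of $|J|$ on the support of $\mu_m$. If $J_0<\pi$, the lowest level on the right has multiplicity $\mu_m(\{\pm J_0\})$, which must then equal $1$. If $J_0=\pi$, all the mass is at $\pi$. In both cases $R_{m,n}(t)=\cos nJ_0$. This is nonnegative for all $n$, so $J_0=0$. We have proved that $R_{m,n}\to1$ when $S=0$.

For general $S$, pass to a subsequence along which $R_{m,n}(L,M,S)\to R$. Let $M'/L\to t'>0$ and $n'\in\Z$ be arbitrary. Choose an even $M_1$ such that $M_1/L$ has a limit in $(0,\min(t,t'))$. Apply Lemma~\ref{lem:psd} to the three triples
\[
 (M_i,S_i,n_i)=(M_1,S,0),\quad(M-M_1,0,-n),\quad(M'-M_1,0,-n').
\]
The four entries involving only the last two triples tend to $1$. Hence the corresponding vectors of the limiting Gram matrix coincide, and $R_{m,n'}(L,M',S)\to R$. Summing over $n'$ gives
\[
 \frac{\Tr_m(T^{M'}U^S)}{\Tr_mT^{M'}}\to R\,\frac{\sum_{n'}\cZ_{m,n'}(s+\ii t')}{\sum_{n'}\cZ_{m,n'}(\ii t')}.
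\]
As $t'\to\infty$, the last fraction tends to $1$ by Poisson summation. The limit of the left side also tends to $1$. Indeed, the lowest level in \eqref{eq:m} is simple, and it comes from the Perron--Frobenius eigenvector on $\mathcal H_m$, which is fixed by $U$. So $R=1$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:spec}]
We have shown that $e^{-fLM}Z_{m,n}\to\cZ_{m,n}(\tau)>0$ for each sector. Proposition~\ref{prop:sector} upgrades this to convergence in $\ell^1$, and it gives the convergence of the field. This proves Theorem~\ref{thm:main}.

Summing over $n$ by Poisson's formula, we obtain
\[
 \sum_{(E,P)}e^{-2\pi(M/L)(E-1/12)+2\pi\ii(S/L)P}\to\frac1{|\eta(\tau)|^2}\sum_{p\in\Z}e^{-\pi t(gm^2+p^2/g)+2\pi\ii smp}
\]
for every $\tau$ and every approximating sequence. The right side is the same sum over the list in Theorem~\ref{thm:spec}. The continuity theorem for Laplace and Fourier transforms completes the proof.
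\end{proof}

\section{FK configurations and comparison to percolation}\label{sec:FK}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
We use the correspondence of \cite{BKW} on the torus, as in \cite{Arg,DSZ,Pin}. By Euler's formula,
\[
 \sqrt q^{\,|\omega|}q^{k(\omega)}=q^{LM/4}\,\sqrt q^{\,\#\text{interfaces}}\,q^{1_{\{\omega\text{ is a cross}\}}}.
\]
Give each configuration the weight $\sqrt q$ per contractible interface. Let $W_{\lambda,j}$ be the total weight of the type $(\lambda,j)$, and $W_0$ that of the trivial and cross configurations together. A shift by one lattice step exchanges the primal and dual lattices, so these two kinds contribute $W_0/2$ each.

Orient each interface, and give each left or right quarter turn the factor $e^{\pm\ii\gamma/4}$. Summing over orientations gives $2\cos\gamma=\sqrt q$ for a contractible interface, while each orientation of a non-contractible one has weight $1$. Summing instead over the interfaces compatible with given arrows gives the six-vertex weights.

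If the orientations of $2j$ interfaces of class $\lambda$ add up to $2k\lambda$, the height function lies in the sector of class $k\lambda$, up to an overall sign. Write $Z_\lambda$ for the weight of the sector of class $\lambda$. Then $Z_{k\lambda}=\sum_j\binom{2j}{j+k}W_{\lambda,j}$ for primitive $\lambda$ and $k\ge1$, and
\[
 \sum_\lambda Z_\lambda\cos(2\theta[\lambda])=W_0+\sum_{\pm\lambda\text{ primitive}}\ \sum_{j\ge1}W_{\lambda,j}(2\cos\theta)^{2j}.
\]
Taking $\theta=\pi/2$ gives $W_0=\sum_\lambda(-1)^{[\lambda]}Z_\lambda$. Taking $\theta=\gamma$ and adding $(q-1)W_0/2$ gives $q^{-LM/4}Z^{\rm FK}$. For a single primitive class, the same binomial identity gives
\[
 \sum_{j\ge1}W_{\lambda,j}(2\cos\theta)^{2j}=2\sum_{k\ge1}Z_{k\lambda}\big(\cos2k\theta-(-1)^k\big),
\]
since both sides vanish at $\theta=\pi/2$ and have the same nonconstant Fourier modes.

By Theorem~\ref{thm:main}, all these expressions converge after multiplication by $e^{-fLM}$. The last one is a power series in $4\cos^2\theta\in[0,4]$ with nonnegative coefficients, so its coefficients converge too. Its limit is not identically zero, which shows that $\cZ^{\rm FK}>0$. The probability of the type $(\lambda,j)$ is $q^jW_{\lambda,j}\,q^{LM/4}/Z^{\rm FK}$, and the theorem follows.
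\end{proof}

For bond percolation, $q=1$ and $g=2/3$, and $Z^{\rm FK}=2^{LM}$ exactly. The theorem then forces $f=\log2$ and $\cZ^{\rm FK}=1$. Both identities are known (see \cite{DSZ} for the second), which checks the normalization in \eqref{eq:Z}. The remaining statements are Pinson's formulas. For example, the probability that percolation has a cluster winding in both directions tends to
\[
 \frac1{\sqrt{6t}\,|\eta(\tau)|^2}\sum_{m,n\in\Z}(-1)^{\gcd(m,n)}\exp\Big(-\frac{2\pi|n-m\tau|^2}{3t}\Big).
\]

For $q=2$, the limit of the partition function is the Ising expression of \cite{FF}. For $q=3$, it is the modular invariant of the three-state Potts model, as identified in \cite{DSZ}. For every $1\le q<4$, Poisson summation gives, as $t\to\infty$,
\[
 \cZ^{\rm FK}(\ii t)\sim e^{\pi\mathsf ct/6},\qquad
 \mathsf c=1-\frac{6(1-g)^2}g=\frac{(3\kappa-8)(6-\kappa)}{2\kappa},\qquad\kappa=\frac4g .
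\]
Thus the central charge read from the lattice partition function is the one associated with SLE$(\kappa)$.

The case $q=4$ is not covered. There $\|G\|_1=1/2$, and the a priori bound in the proof of Proposition~\ref{prop:bethe} fails. We also obtain no rate of convergence.

\begin{thebibliography}{99}
\small
\bibitem{Arg} L.-P. Arguin, Homology of Fortuin--Kasteleyn clusters of Potts models on the torus, \emph{J. Stat. Phys.} 109 (2002).
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, Conformal invariance of the six-vertex model's height function, arXiv:2610.07454.
\bibitem{BKW} R. J. Baxter, S. B. Kelland, F. Y. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, \emph{J. Phys. A} 9 (1976).
\bibitem{BCR} C. Berg, J. P. R. Christensen, P. Ressel, \emph{Harmonic Analysis on Semigroups}, Springer, 1984.
\bibitem{BdT} C. Boutillier, B. de Tili\`ere, Loop statistics in the toroidal honeycomb dimer model, \emph{Ann. Probab.} 37 (2009).
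\bibitem{Car} J. L. Cardy, Operator content of two-dimensional conformally invariant theories, \emph{Nucl. Phys. B} 270 (1986).
\bibitem{DdV} C. Destri, H. J. de Vega, Unified approach to thermodynamic Bethe ansatz and finite size corrections for lattice models and field theories, \emph{Nucl. Phys. B} 438 (1995).
\bibitem{DSZ} P. Di Francesco, H. Saleur, J.-B. Zuber, Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models, \emph{J. Stat. Phys.} 49 (1987).
\bibitem{DG} J. Dub\'edat, R. Gheissari, Asymptotics of height change on toroidal Temperleyan dimer models, \emph{J. Stat. Phys.} 159 (2015).
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, The Bethe ansatz for the six-vertex and XXZ models: an exposition, \emph{Probab. Surv.} 15 (2018).
\bibitem{DKMO} H. Duminil-Copin, A. Karrila, I. Manolescu, M. Oulamara, Delocalization of the height function of the six-vertex model, \emph{J. Eur. Math. Soc.} 26 (2024).
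\bibitem{DKKMT} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, On the six-vertex model's free energy, \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.
\bibitem{FF} A. E. Ferdinand, M. E. Fisher, Bounded and inhomogeneous Ising models. I, \emph{Phys. Rev.} 185 (1969).
\bibitem{GL} A. Glazman, P. Lammers, Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models, \emph{Comm. Math. Phys.} 406 (2025).
\bibitem{GP} A. Glazman, R. Peled, On the transition between the disordered and antiferroelectric phases of the 6-vertex model, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{GJ} J. Glimm, A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.
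\bibitem{JP} M. Jarnicki, P. Pflug, \emph{Separately Analytic Functions}, European Mathematical Society, 2011.
\bibitem{KS} A. Kemppainen, S. Smirnov, Configurations of FK Ising interfaces and hypergeometric SLE, arXiv:1704.02823.
\bibitem{KBP} A. Kl\"umper, M. T. Batchelor, P. A. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, \emph{J. Phys. A} 24 (1991).
\bibitem{Koz} K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, \emph{Comm. Math. Phys.} 357 (2018).
\bibitem{LPS} R. Langlands, P. Pouliot, Y. Saint-Aubin, Conformal invariance in two-dimensional percolation, \emph{Bull. Amer. Math. Soc.} 30 (1994).
\bibitem{Lie} E. H. Lieb, Exact solution of the F model of an antiferroelectric, \emph{Phys. Rev. Lett.} 18 (1967).
\bibitem{Lis} M. Lis, On delocalization in the six-vertex model, \emph{Comm. Math. Phys.} 383 (2021).
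\bibitem{OAI} OpenAI, Square-lattice FK interfaces and nested loops for $1\le q<4$, preprint (2026), github.com/openai/math.
\bibitem{Pin} H. T. Pinson, Critical percolation on the torus, \emph{J. Stat. Phys.} 75 (1994).
\bibitem{RS} H. Reeh, S. Schlieder, Bemerkungen zur Unit\"ar\"aquivalenz von Lorentzinvarianten Feldern, \emph{Nuovo Cimento} 22 (1961).
\bibitem{YY} C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions. I. Proof of Bethe's hypothesis for ground state in a finite system, \emph{Phys. Rev.} 150 (1966).
\end{thebibliography}

\end{document}
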